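# One-Step Estimation of Latent Class Models at the Oracle Rate in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimation of a mixture of $k$ product distributions on $d$ categorical variables. For every fixed $k$ and alphabet size, we give a polynomial-time estimator that is itself such a mixture and has total variation error of order $\sqrt{d/n}$, up to logarithmic factors. This rate is minimax optimal up to those factors. No separation, rank or incoherence condition is imposed, and weights and response probabilities may be arbitrarily small. The estimator updates a spectral pilot by one linear step, using a score from which the nuisance directions have been projected out. We handle the singular information by measuring errors in a quotient of the parameter space.

## 1. Introduction

Multivariate categorical data arise in surveys, educational tests and crowdsourcing. They are commonly described by the latent class model (Lazarsfeld and Henry, 1968; Dawid and Skene, 1979). Each subject belongs to one of $k$ unobserved classes, and the $d$ responses are independent given the class. The data therefore follow a mixture of $k$ product distributions.

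Two lines of work address the estimation of this distribution without assumptions on the classes. Minimum distance methods (Yatracos, 1985) reach total variation error $\varepsilon$ with about $d/\varepsilon^2$ observations, but take time exponential in $d$. Moment methods run in polynomial time for fixed $k$ (Freund and Mansour, 1999; Feldman, O'Donnell and Servedio, 2008; Chen and Moitra, 2019). Their guarantees, however, call for a sample size that is a large power of $d/\varepsilon$.

It is natural to ask whether one estimator can have both properties. For Gaussian location mixtures with bounded means, Doss, Wu, Yang and Zhou (2023) posed this question and He and Cheng (2026) answered it. To our knowledge, it has remained open for mixtures of product distributions.

In this paper, we answer it affirmatively, up to logarithmic factors. We show that
$$n=\frac{d}{\varepsilon^2}\,\{kq\log (d/\varepsilon)\}^{O(1)}$$
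observations suffice for an arbitrary mixture on an alphabet of size $q$, in time polynomial for fixed $k$ and $q$. Our starting point is an idea that He, Sun, Tian, Ying and Feng (2023) developed for longitudinal networks. They take a spectral pilot that misses the oracle rate, project the nuisance out of the score, and solve the linearized equation modulo the null space of a singular information matrix. In their model this null space comes from rotations and centering, and is explicit. In ours it depends on the unknown classes, and the nonzero eigenvalues can be arbitrarily small.

Section 2 specifies the model. Section 3 constructs the one-step estimator and its pilot. Section 4 combines them into an estimator for arbitrary mixtures and states the main result, Theorem 4. Section 5 discusses limitations. All proofs are in the appendices.

## 2. Latent Class Model

### 2.1. Notation and Model Specification

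Let $\Omega=[q]^d$ with $q\ge2$, and put $D=dq$. An *array* is a $d\times q$ matrix. Let $\Delta$ be the set of arrays whose rows are probability vectors, and $\mathcal T$ the space of arrays whose rows sum to zero. For any array $u$, write $P[u](x)=\prod_j u_{j,x_j}$. We observe $n\ge3$ independent draws from
$$P^\star=\sum_{a=1}^k w_aP[\mu_a],\qquad \mu_a\in\Delta,\quad w_a\ge0,\quad \sum_a w_a=1. \tag{1}$$

The indicator array of $x\in\Omega$ is $e(x)_{js}=1\{x_j=s\}$. For a set of items $B\subset[d]$, $u^B$ keeps the rows of $u$ in $B$, and $F^B$ is the marginal of a signed measure $F$. We write $\int bF=\sum_xb(x)F(x)$ and $\|F\|_1=\sum_x|F(x)|$, so the total variation distance is half the $\|\cdot\|_1$ distance. For $Z\subset[d]\times[q]$, put $u(Z)=\sum_{(j,s)\in Z}u_{js}$.

The relation $x\lesssim y$ means $x\le Cy$, and $x\lessapprox y$ means $x\le(kq\log n)^Cy$, for a universal constant $C$. "With high probability" means with probability $1-O(n^{-5})$. Running times count real arithmetic operations, with singular value decompositions treated as exact.

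### 2.2. Oracle Error Rate and Technical Challenges

If the class labels were observed, classwise frequencies would estimate $P^\star$ with error $O(\sqrt{kD/n})$. For fixed $k$ and $q$, we call $\sqrt{d/n}$ the oracle rate. It is classical that no estimator improves on it when $d\le n$, even for $k=1$. One applies Fano's or Assouad's lemma to products of Bernoulli variables with means $1/2\pm c/\sqrt n$.

There are four obstacles to reaching this rate in polynomial time.

1. Nearly coincident classes make the information matrix nearly singular. Spectral methods then locate the $\mu_a$ only to within $(d/n)^{1/4}$.
2. A class of very small weight cannot be located at all. It is negligible in total variation but not in the $\chi^2$ geometry of the usual Newton step.
3. The Gaussian arguments use the independence of projections on orthogonal subspaces. Product distributions have no such property.
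4. When response probabilities are close to zero, different classes have very different natural norms.

Section 3 deals with the first three obstacles, and Section 4 with the last.

## 3. Generalized One-Step Estimator

In this section $X_1,\dots,X_N$ is a sample from (1) of size $N\le n$. Put
$$L=1200\,k^2\log n,\qquad \delta=C_1k^2\sqrt{DL\log^3n/N},$$
where $C_1$ is a large universal constant, and assume $\delta\le1$. Then $\delta\lessapprox\sqrt{d/N}$.

Fix a positive reference array $\rho$. Arrays carry the inner product $\langle u,v\rangle=\sum u_{js}v_{js}/\rho_{js}$ and the norm $\|\cdot\|$. Fix also a *pilot*, that is, a weight vector $\check w$ and arrays $\check\mu_1,\dots,\check\mu_k\in\Delta$. Define
$$\mathcal A=\{a:\check w_a\ge\delta\},\qquad Q_a=P[\check\mu_a],\qquad Q=\sum_{a\in\mathcal A}\check w_aQ_a,\qquad \dot Q_a[v]=\partial_zP[\check\mu_a+zv]\big|_{z=0}.$$
An update is a collection $r=(r_a)_{a\in\mathcal A}\in\mathcal T^{\mathcal A}$. Its linear effect and its size are
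$$\mathcal L(r)=\sum_{a\in\mathcal A}\check w_a\dot Q_a[r_a],\qquad \|r\|_{\check w}^2=\sum_{a\in\mathcal A}\check w_a\|r_a\|^2 .$$
For $c\in\mathbb R^{\mathcal A}$ and $I\subset[d]$, the norm
$$|c|_I=\Big\|\sum_a c_aQ_a^I\Big\|_1+n^{-1}\|c\|_1$$
measures how well the items in $I$ detect the contrast $c$ between classes.

The score has four ingredients, all computed from the pilot and $\rho$ alone.

*Blocks.* Lemma 7 partitions $[d]$ into a family $\mathcal B$ of intervals and a set $J$ of single items, such that $|\mathcal B|+|J|\lessapprox1$ and
$$|c|_{[d]}\le8k\,|c|_{B^c}\qquad\text{for all }c\text{ and all }B\in\mathcal B. \tag{2}$$

*Instruments.* For each $B\in\mathcal B$, Lemma 8 gives at most $k$ functions $b_{Bl}$ of the items outside $B$, with values in $[-1,1]$. Writing $\beta_{Bla}=\int b_{Bl}Q_a$, they satisfy
$$|c|_{B^c}\lessapprox\max_l\Big|\sum_ac_a\beta_{Bla}\Big|+n^{-1}\|c\|_1 . \tag{3}$$

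*Nuisance projection.* Let $\Pi_B^\perp$ be the orthogonal projection onto the arrays in $\mathcal T$ that are supported on $B$ and orthogonal to $\check\mu_1^B,\dots,\check\mu_k^B$. Put $\Pi^\perp=\sum_{B\in\mathcal B}\Pi_B^\perp$. The remaining space $\mathcal N=(\mathrm I-\Pi^\perp)\mathcal T$ has dimension at most $k|\mathcal B|+q|J|\lessapprox1$.

*Test functions.* Lemma 8 also gives $M\lessapprox1$ functions $\varphi_l:\Omega\to[-1,1]$ such that
$$\|\mathcal L(r)\|_1\lessapprox\max_l\Big|\int\varphi_l\,\mathcal L(r)\Big|+n^{-1}\|r\|_{\check w}\qquad\text{for all }r\in\mathcal N^{\mathcal A}. \tag{4}$$

Let $\psi(x)$ collect the arrays $b_{Bl}(x)\,\Pi_B^\perp e(x)$ and the numbers $\varphi_l(x)$. Let $\|\cdot\|_{\max}$ be the largest norm of a component. The linearized score is
$$S(r)=\frac1N\sum_{i=1}^N\psi(X_i)-\int\psi\,\{Q+\mathcal L(r)\}.$$
Let $\hat r$ minimize $\|S(r)\|_{\max}$, to within $1/n$, over the convex set
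$$\mathcal C=\{r:\ \check\mu_a+r_a\in\Delta\text{ for all }a\in\mathcal A,\ \ \|r\|_{\check w}^2\le2\delta\}.$$
The one-step estimator is the mixture
$$\hat P=\sum_{a\in\mathcal A}\check w_aP[\check\mu_a+\hat r_a]+\sum_{a\notin\mathcal A}\check w_aQ_a. \tag{5}$$

**Remark 1.** The mean of $b_{Bl}(X)e(X)^B$ is $\sum_aw_a\beta^\star_{Bla}\mu_a^B$, where $\beta^\star_{Bla}=\int b_{Bl}P[\mu_a]$. The coefficients $\beta^\star$ are nuisance parameters, and the pilot estimates them only at the quarter rate. To first order, their errors lie in the span of the $\check\mu_a^B$. The projection removes this span and leaves a product of two quarter-rate errors.

### 3.1. Theory

We use the following conditions. Section 4 shows how to arrange both for an arbitrary mixture.

**Condition 1.**
(i) $\rho_{js}\ge1/D$, $\sum_s\rho_{js}\le2$, and $\sum_aw_a\mu_{ajs}\le2\rho_{js}$, for all $j,s$.
(ii) $\sum_{j,s}\mu_{ajs}/\rho_{js}\le DL$ for every $a$.

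**Condition 2.**
(i) $\max_a|\check w_a-w_a|\le1/n$ and $\sum_aw_a\|\check\mu_a-\mu_a\|^2\le\delta$.
(ii) For every $a\in\mathcal A$, the set $Z_a=\{(j,s):\check\mu_{ajs}<\rho_{js}/4\}$ has $\rho(Z_a)\le L$.

Condition 2(i) asks only for the quarter rate. Condition 2(ii) says that $\rho$ is a suitable scale for each class of appreciable weight.

**Theorem 1.** *The estimator (5) can be computed in time $n^{O(k)}$. Suppose that $\rho$ and the pilot are fixed and satisfy Conditions 1(i) and 2. Then, with high probability,*
$$\|\hat P-P^\star\|_1\lessapprox\sqrt{d/N}.$$

### 3.2. Related Works

Table 1 compares the available guarantees for fixed $k$ and $q$. The notation $\tilde O$ hides logarithmic factors. For the two moment methods we list the stated bound on time and sample size together.

**Table 1.** Sample size sufficient for total variation error $\varepsilon$.

| Method | Components | Sample size | Polynomial time |
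|---|---|---|---|
| Minimum distance over a net | arbitrary products | $\tilde O(d/\varepsilon^2)$ | no |
| Feldman et al. (2008) | arbitrary products | $(d/\varepsilon)^{O(k^3)}$ | yes |
| Chen and Moitra (2019) | binary products | $(d/\varepsilon)^{O(k^2)}$ | yes |
| Suresh et al. (2014) | spherical Gaussians | $\tilde O(d/\varepsilon^4)$ | yes |
| He and Cheng (2026) | unit-covariance Gaussians, bounded means | $O(d/\varepsilon^2)$ | yes |
| Theorem 4 | arbitrary products | $\tilde O(d/\varepsilon^2)$ | yes |

Other polynomial-time results for product mixtures assume incoherence and full rank (Jain and Oh, 2014) or separation (Gordon et al., 2024). For Gaussian location mixtures, Do and Dao (2026) obtain a guarantee that is polynomial jointly in $k$.

The closest work is that of He and Cheng (2026). They also correct a spectral estimate by recovering the terms that are linear in the missed directions. They use Hermite contractions and a moment comparison for Gaussian mixtures with bounded means. Neither tool is available here, and Proposition 2 below takes their place.

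Several of our other tools are adapted from earlier work:

- Cross moments between disjoint sets of items appear in Chaudhuri and Rao (2008).
- Clustering, followed by a grid search in a spectral subspace and a selection step, is the scheme of Suresh et al. (2014).
- Lemma 7 is a quantitative analogue of the rank-growth arguments of Chen and Moitra (2019) and Gordon and Schulman (2022). It uses the determinant potential of Awerbuch and Kleinberg (2008).
- Lemma 8 is a regularized form of the Lewis weight iteration of Cohen and Peng (2015).

### 3.3. Geometric Interpretation on the Quotient Space

Two updates with the same image under $\mathcal L$ change the distribution in the same way to first order, and they have the same score. The score is thus a function on the quotient $\mathcal T^{\mathcal A}/\ker\mathcal L$, whose natural norm is $\|\mathcal L(\cdot)\|_1$. The next result says that the score is well conditioned in this norm, however close the classes are.

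**Proposition 2.** *Assume Conditions 1(i) and 2(ii), and (2)–(4). For every $r\in\mathcal T^{\mathcal A}$,*
$$\|\mathcal L(r)\|_1\lessapprox\|S(r)-S(0)\|_{\max}+n^{-1}\|r\|_{\check w}.$$

This plays the role of the restricted eigenvalue bound of He, Sun, Tian, Ying and Feng (2023). The update $\hat r$ need not estimate the parameter error well. It only has to estimate its equivalence class.

### 3.4. Initial Estimation

We construct a list of pilots. All singular vectors and projections refer to $\langle\cdot,\cdot\rangle$.

1. For each interval $B\subset[d]$ with at least two items, form $M_B=N^{-1}\sum_ie(X_i)^{B^c}\otimes e(X_i)^B$. Let $\mathcal W_B$ be the span of its top $k$ right singular vectors. For a single item, let $\mathcal W_B$ consist of all arrays supported on that item.
2. For each partition of $[d]$ into at most $4k+1$ intervals, let $\mathcal W$ be the direct sum of the spaces $\mathcal W_B$. Take a $1/n$-net of the ball of radius $\sqrt{DL}$ in $\mathcal W$, and project its points onto $\Delta$.
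3. List all $k$-tuples of these points, each with every weight vector whose entries are multiples of $1/n$.

**Theorem 3.** *The list has size $n^{O(k^2(k+q))}$ and can be computed in time of the same form. If $\rho$ is fixed and satisfies Condition 1, then with high probability some pilot on the list satisfies Condition 2(i).*

## 4. Estimator for Arbitrary Mixtures

We will show that when Condition 1(ii) or 2(ii) fails, a threshold rule divides the classes into two groups almost without error. This suggests a recursion.

Divide the sample into $3k+1$ batches of size $n_0=\lfloor n/(3k+1)\rfloor$. Label them $(\kappa,1),(\kappa,2),(\kappa,3)$ for $\kappa\le k$, and reserve the last one. For an array $g$ with entries in $[0,1]$, put $T_g(x)=\sum_jg_{j,x_j}$. For $E\subset\Omega$, the following procedure returns a list of mixtures with at most $\kappa$ components.

**Procedure $\mathrm{List}(E,\kappa)$.**

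1. From each batch $(\kappa,\cdot)$, keep the first $N$ observations that fall in $E$, where $N$ is the smallest of the three counts. Put the uniform distribution on the list. Stop if $N=0$ or $\delta>1$.
2. Let $\rho_{js}$ be the frequency of $\{x_j=s\}$ in the first subsample, plus $1/D$.
3. Compute the pilots with $\kappa$ components from the second subsample. Update each by (5), using the third subsample, and add the results to the list.
4. Let $g$ range over the array $(1/(D\rho_{js}))_{j,s}$ and the indicator arrays of the sets $Z_a$ of all pilots. For each $g$, each $\theta\in\{0,\dots,d\}$, each $1\le\kappa'<\kappa$ and each $\pi\in\{0,1/n,\dots,1\}$, add all mixtures $\pi P_1+(1-\pi)P_2$ with
$$P_1\in\mathrm{List}(E\cap\{T_g\le\theta\},\kappa'),\qquad P_2\in\mathrm{List}(E\cap\{T_g>\theta\},\kappa-\kappa').$$

The final estimator $\hat P_n$ is chosen from $\mathrm{List}(\Omega,k)$ by the minimum distance rule (F4) of Appendix A, using the reserved batch.

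**Theorem 4.** *There is a universal constant $C$ such that the following holds for all $k,d,q,n$ and every $P^\star$ of the form (1). The estimator $\hat P_n$ is a mixture of at most $k$ product distributions. It is computed by a randomized algorithm in time $(nd)^{O(k^3(k+q))}$. With probability at least $1-1/n$,*
$$\|\hat P_n-P^\star\|_1\le(kq\log n)^C\sqrt{d/n}.$$

The expected error has the same order, because the distance is bounded. By Section 2.2, for fixed $k$ and $q$ there is no gap between the statistical and the polynomial-time rate, beyond logarithmic factors.

## 5. Discussion

One linear step turns a quarter-rate pilot into a nearly minimax estimator of an arbitrary latent class distribution. Several questions remain.

First, we have not removed the logarithmic factors, and the polynomial dependence of the error on $k$ and $q$ is not sharp.

Second, the running time has a large exponent, so the result is theoretical and we report no numerical study. Some growth of the exponent with $k$ is expected, because the problem contains the learning of decision trees (Feldman et al., 2008).

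Third, our argument discards classes of weight below $\delta$. It therefore does not give the oracle rate in Hellinger distance.

Finally, it would be of interest to treat continuous items, such as Gaussian components with arbitrary diagonal covariances.

## Appendix A. Preliminaries

### A.1. Cited results

**(F1) Matrix Bernstein inequality** (Tropp, 2012, Theorem 1.6). Let $Y_i$ be independent centered matrices with dimensions at most $n$ and $\|Y_i\|_{\rm op}\le R$. Let $\sigma^2$ bound the operator norms of $\sum\mathbb EY_iY_i^\top$ and $\sum\mathbb EY_i^\top Y_i$. Then $\|\sum Y_i\|_{\rm op}\lesssim\sigma\sqrt{\log n}+R\log n$ with probability at least $1-n^{-10}$. This includes vectors.

**(F2) Markov's polynomial inequality.** A real polynomial $p$ of degree at most $\Lambda$ satisfies $|p'(0)|\le2\Lambda^2\max_{[0,1]}|p|$. By duality, the same holds for polynomials with values in a normed space.

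**(F3) Auerbach's lemma.** A finite-dimensional normed space has a basis of unit vectors whose dual basis consists of functionals of norm one.

**(F4) Minimum distance selection** (Devroye and Lugosi, 2001, Chapter 6). Given distributions $P_1,\dots,P_m$, let $A$ range over the sets $\{P_i>P_j\}$. Let $\hat P$ be the $P_i$ that minimizes $\max_A|P_i(A)-\bar P(A)|$, where $\bar P$ is an empirical measure. Then, for every distribution $P$,
$$\|\hat P-P\|_1\le3\min_i\|P_i-P\|_1+4\max_A|\bar P(A)-P(A)|.$$

We also use a consequence of the Chernoff bounds. A sum $T$ of independent $[0,1]$-valued variables with mean $m$ satisfies $m-\sqrt{2mx}\le T\le m+\sqrt{2mx}+x$ with probability at least $1-2e^{-x}$. Taking $x=10\log n$ gives
$$\Pr\big(|\sqrt T-\sqrt m|>5\sqrt{\log n}\big)\le2n^{-10}. \tag{6}$$

### A.2. Expansions of product distributions

Lemmas 5 and 6 assume Conditions 1(i) and 2(ii).

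**Lemma 5.** *If $a\in\mathcal A$ and $\check\mu_a+v\in\Delta$, then*
$$\|P[\check\mu_a+v]-Q_a\|_1\lesssim\sqrt L\,\|v\|,\qquad \|P[\check\mu_a+v]-Q_a-\dot Q_a[v]\|_1\lesssim L\|v\|^2 .$$

*Proof.* Write $\nu=\check\mu_a$ and $Z=Z_a$. Let $v$ be any complex array with zero row sums. Off $Z$, we have $|\nu_{js}+v_{js}|\le\nu_{js}+\operatorname{Re}v_{js}+|v_{js}|^2/(2\nu_{js})$. On $Z$, we have $|\nu_{js}+v_{js}|\le\nu_{js}+\operatorname{Re}v_{js}+2|v_{js}|$. Hence
$$\|P[\nu+v]\|_1=\prod_j\sum_s|\nu_{js}+v_{js}|\le\exp\Big\{\frac12\sum_{Z^c}\frac{|v_{js}|^2}{\nu_{js}}+2\sum_Z|v_{js}|\Big\}. \tag{7}$$
The first sum is at most $4\|v\|^2$. The second is at most $\sqrt L\|v\|$, by Cauchy–Schwarz.

Put $y=\sqrt L\|v\|$. By (7), the polynomial $z\mapsto P[\nu+zv/y]$ has norm at most $e^{12}$ on $|z|=2$. By Cauchy's estimates, the term of degree $t$ in the expansion of $P[\nu+v]$ has norm at most $e^{12}(y/2)^t$. Summing proves both claims when $y\le1$. When $y>1$, they follow from $\|P[\nu+v]-Q_a\|_1\le2$ and $\|\dot Q_a[v]\|_1\lesssim y$. ∎

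The next lemma shows that moving all classes in a common direction preserves the cancellation in a contrast.

**Lemma 6.** *For $u\in\mathcal T$ and $c\in\mathbb R^{\mathcal A}$, we have $\|\sum_ac_a\dot Q_a[u]\|_1\lessapprox\|u\|\,|c|_{[d]}$.*

*Proof.* By homogeneity, take $\|u\|=L^{-1/2}$. Write $u=u^+-u^-$ for the positive and negative parts. Put $t_j=\sum_su^+_{js}=\sum_su^-_{js}$. Since the rows of $\rho$ sum to at most two, $t_j\le\|u^{\{j\}}\|\le1$. Define $v^\pm_a\in\mathcal T$ by $v^\pm_{ajs}=u^\pm_{js}-t_j\check\mu_{ajs}$, and set
$$G^\pm(z)=\sum_ac_aP[\check\mu_a+zv_a^\pm].$$

For $z\in[0,1]$, consider the Markov kernel that acts independently on each item $j$. It keeps $x_j$ with probability $1-zt_j$, and replaces it by $s$ with probability $zu_{js}^\pm$. This kernel does not depend on $a$, and it maps $Q_a$ to $P[\check\mu_a+zv^\pm_a]$. Markov kernels contract $\|\cdot\|_1$, so
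$$\|G^\pm(z)\|_1\le\Big\|\sum_ac_aQ_a\Big\|_1\qquad(0\le z\le1). \tag{8}$$

Now apply (7) with $v=zv_a^\pm$. We have
$$\sum_{Z_a^c}\frac{(v^\pm_{ajs})^2}{\check\mu_{ajs}}\le8\|u\|^2+2\sum_jt_j^2\le10,\qquad \sum_{Z_a}|v_{ajs}^\pm|\le\sqrt L\|u\|+\Big(\sum_jt_j^2\Big)^{1/2}\check\mu_a(Z_a)^{1/2}\le2,$$
where we used $\check\mu_a(Z_a)\le L/4$. Thus $\|G^\pm(z)\|_1\le e^{28}\|c\|_1$ on $|z|=2$.

Let $\Lambda=\lceil\log_2(e^{28}n)\rceil$. By Cauchy's estimates, the Taylor polynomial of $G^\pm$ of degree $\Lambda$ differs from $G^\pm$ by at most $\|c\|_1/n$ on $[0,1]$. By (8), this polynomial is bounded there by $|c|_{[d]}$. So (F2) gives $\|(G^\pm)'(0)\|_1\le2\Lambda^2|c|_{[d]}$. Finally, $v_a^+-v_a^-=u$, so $(G^+)'(0)-(G^-)'(0)=\sum_ac_a\dot Q_a[u]$. ∎

### A.3. Blocks and norming functions

**Lemma 7.** *In time $n^{O(k)}$ one can compute a partition that, with high probability, satisfies (2) and has $|\mathcal B|-1\le|J|\le k\log_2(2n\sqrt k)$.*

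*Proof. Step 1: construction.* For $0\le i<j\le d$, let $\Gamma(i,j)=\sup_{c\ne0}|c|_{[j]}/|c|_{[i]}$. On the $\ell_1$ unit sphere, these norms are at least $1/n$ and are $2$-Lipschitz. Each value $\|\sum c_aQ_a^I\|_1$ is the mean of a variable bounded by $k$ under the average of the $Q_a^I$. Simulation on a net of mesh $1/(100n)$ therefore gives all $\Gamma(i,j)$ to within a factor two, in time $n^{O(k)}$.

Start from $i=0$. Let $j$ be the first index whose estimate of $\Gamma(i,j)$ exceeds $4k$. Put $\{i+1,\dots,j-1\}$ in $\mathcal B$ if it is nonempty, put $j$ in $J$, and restart from $i=j$. If there is no such $j$, the remaining items form the last block.

*Step 2: proof of (2).* A block $B$ that starts at $i+1$ satisfies $|c|_{[i]\cup B}\le8k|c|_{[i]}$ for all $c$. Let $K$ be the set of items after $B$. For any $I$ disjoint from $K$, the product structure gives
$$|c|_{I\cup K}=\sum_{x_K}\big|(c_aQ_a^K(x_K))_a\big|_I .$$
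Applying this with $I=[i]\cup B$ and with $I=[i]$ proves (2).

*Step 3: counting.* Let $k'=|\mathcal A|$. Let $V_i$ be the largest absolute determinant of $k'$ vectors in the dual unit ball of $|\cdot|_{[i]}$. These balls increase with $i$. They contain $[-1/n,1/n]^{k'}$ and lie in $[-2,2]^{k'}$. Hence $n^{-k'}\le V_i\le(2\sqrt k)^{k'}$.

When $j$ enters $J$, some $c\ne0$ has $|c|_{[j]}\ge2k|c|_{[i]}$. Choose $g$ in the dual ball for $[j]$ with $g\cdot c=|c|_{[j]}$. Expand $g=\sum x_lg_l$ in a basis attaining $V_i$. Then $\sum|x_l|\ge2k$, so some $|x_l|\ge2$. Replacing $g_l$ by $g$ shows that $V_j\ge2V_i$. The bound on $|J|$ follows. ∎

**Lemma 8.** *Let $f=(f_1,\dots,f_M)^\top$ be signed measures and $R$ a distribution, with $M\le n^{O(1)}$ and $\|f(x)\|_2\le n^{O(1)}R(x)$. Suppose that $f$ and $R$ can be evaluated, and $R$ sampled, in time $n^{O(1)}$. Then in time $n^{O(1)}$ one can construct functions $b_1,\dots,b_M$ with values in $[-1,1]$ such that, with high probability,*
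$$\|c^\top f\|_1\lesssim M\max_l\Big|\int b_l\,c^\top f\Big|+n^{-1}\|c\|_2\qquad\text{for all }c .$$

*Proof.* We work on the support of $R$, and set $b=0$ elsewhere. Put $h_0=R$ and define recursively
$$G_t=\sum_x\frac{f(x)f(x)^\top}{h_t(x)},\qquad A_t=G_t+n^{-2}\mathrm I,\qquad h_{t+1}=R+\big(f^\top\hat A_t^{-1}f/M\big)^{1/2}.$$
Here $\hat A_t$ is a symmetric simulation estimate with $A_t/2\preceq\hat A_t\preceq2A_t$. Since $h_t\ge R$, the entries of $G_t$ are means under $R$ of polynomially bounded variables. Polynomially many draws therefore suffice, by Hoeffding's inequality.

By Cauchy–Schwarz,
$$\|h_{t+1}\|_1\le1+\{\|h_t\|_1\operatorname{tr}(\hat A_t^{-1}G_t)/M\}^{1/2}\le1+(2\|h_t\|_1)^{1/2}.$$
So $\|h_t\|_1\le4$ for all $t$.

Let $\gamma_t=\max\{1,\sup h_{t+1}/h_t\}$. Then $A_{t+1}\succeq A_t/\gamma_t$, hence $\hat A_{t+1}\succeq\hat A_t/(4\gamma_t)$, and hence $\gamma_{t+1}\le2\sqrt{\gamma_t}$. Since $\gamma_0\le n^{O(1)}$, we have $\gamma_t\le8$ after $O(\log\log n)$ steps.

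For this $t$, put $b=\hat A_t^{-1/2}f/(8\sqrt M\,h_t)$. Then $\|b(x)\|_2\le h_{t+1}(x)/(8h_t(x))\le1$, and $\int b\,c^\top f=\hat A_t^{-1/2}G_tc/(8\sqrt M)$. Finally,
$$\|c^\top f\|_1\le2(c^\top A_tc)^{1/2}=2\|A_t^{-1/2}(G_t+n^{-2}\mathrm I)c\|_2\le2\sqrt2\,\|\hat A_t^{-1/2}G_tc\|_2+2n^{-1}\|c\|_2 .\qquad∎$$

For (3), take $f_a=Q_a^{B^c}$ and let $R$ be their average. For (4), let the $f_l$ be the images under $\mathcal L$ of an orthonormal basis of $(\mathcal N^{\mathcal A},\|\cdot\|_{\check w})$. Let $R$ be the average, over $a\in\mathcal A$ and $j\in[d]$, of $Q_a$ with item $j$ made uniform. Then $|f_l|\le2kDR$.

## Appendix B. Technical Results for the One-Step Estimator

We first compute the block components of the score. For $r_a\in\mathcal T$, the product rule gives
$$\int b_{Bl}\,e^B\,\dot Q_a[r_a]=\beta_{Bla}\,r_a^B+\Big(\int b_{Bl}\dot Q_a[r_a^{B^c}]\Big)\check\mu_a^B .$$
Since $\Pi^\perp_B$ annihilates every $\check\mu_a^B$,
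$$S_{Bl}(r)=\Pi_B^\perp\Big\{\frac1N\sum_ib_{Bl}(X_i)e(X_i)-\sum_{a\in\mathcal A}\check w_a\beta_{Bla}r_a\Big\}. \tag{9}$$

### B.1. Proof of Proposition 2

Write $\eta=\|S(r)-S(0)\|_{\max}+n^{-1}\|r\|_{\check w}$.

*Step 1: one block.* Fix $B\in\mathcal B$ and put $u_a=\check w_a\Pi_B^\perp r_a\in\mathcal T$. By (9), $\|\sum_a\beta_{Bla}u_a\|\le\eta$ for every $l$. Also $\sum_a\|u_a\|\le\|r\|_{\check w}$. For an array $v$ with $\|v\|=1$, let $c(v)=(\langle u_a,v\rangle)_a$. Then (2) and (3) give $|c(v)|_{[d]}\lessapprox\eta$.

Take an Auerbach basis $c^{(l)}$ for $|\cdot|_{[d]}$, with dual basis $g^{(l)}$. Then $u_a=\sum_lc_a^{(l)}\tilde u_l$, where $\tilde u_l=\sum_ag_a^{(l)}u_a\in\mathcal T$. Moreover,
$$\|\tilde u_l\|=\sup_{\|v\|=1}g^{(l)}\cdot c(v)\lessapprox\eta .$$
Lemma 6 now yields
$$\Big\|\sum_a\dot Q_a[u_a]\Big\|_1\le\sum_l\Big\|\sum_ac_a^{(l)}\dot Q_a[\tilde u_l]\Big\|_1\lessapprox\eta .$$
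Summing over the $|\mathcal B|\lessapprox1$ blocks gives $\|\mathcal L(\Pi^\perp r)\|_1\lessapprox\eta$.

*Step 2: the remaining directions.* Put $r'=r-\Pi^\perp r\in\mathcal N^{\mathcal A}$, so that $\|r'\|_{\check w}\le\|r\|_{\check w}$. Since $|\varphi_l|\le1$,
$$\Big|\int\varphi_l\mathcal L(r')\Big|\le\Big|\int\varphi_l\mathcal L(r)\Big|+\|\mathcal L(\Pi^\perp r)\|_1\lessapprox\eta .$$
By (4), $\|\mathcal L(r')\|_1\lessapprox\eta$. Adding the two parts proves the claim. ∎

### B.2. Proof of Theorem 1

*Step 1: computation.* Lemmas 7 and 8 provide the ingredients of the score, and (2)–(4) hold with high probability. The coefficients of the affine map $S$ are means of bounded functions under $Q_a$, possibly with one item held fixed. We simulate them to accuracy $n^{-4}$. This changes $S$ by $O(1/n)$ on $\mathcal C$, which is negligible below. Minimizing $\|S\|_{\max}$ over $\mathcal C$ is then a convex program of polynomial size.

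*Step 2: linearization.* Put $r^\star_a=\mu_a-\check\mu_a$ for all $a\le k$. Since $\delta\ge2/n$, Condition 2(i) gives
$$w_a\ge\check w_a/2\ge\delta/2\quad(a\in\mathcal A),\qquad \sum_{a\notin\mathcal A}w_a\le2k\delta .$$
Hence $r^\star\in\mathcal C$, and $\|r_a^\star\|^2\le2$ for $a\in\mathcal A$. By Lemma 5,
$$\|P^\star-Q-\mathcal L(r^\star)\|_1\lessapprox\delta,\qquad\|\hat P-Q-\mathcal L(\hat r)\|_1\lessapprox\delta. \tag{10}$$

*Step 3: the score at the truth.* The scalar components of $S(r^\star)$ are $\lessapprox\delta$ with high probability, by (10) and Hoeffding's inequality.

For a block component, $b_{Bl}(X)$ and $e(X)^B$ are independent given the class. Also $\Pi_B^\perp\mu_a=\Pi_B^\perp r_a^\star$ for every $a\le k$. Thus (9) gives
$$\mathbb E\,S_{Bl}(r^\star)=\Pi_B^\perp\Big\{\sum_{a\notin\mathcal A}w_a\beta_{Bla}^\star r_a^\star+\sum_{a\in\mathcal A}(w_a\beta^\star_{Bla}-\check w_a\beta_{Bla})r_a^\star\Big\}.$$
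By Cauchy–Schwarz, the first sum has norm at most $(2k\delta\cdot\delta)^{1/2}$. In the second sum, Lemma 5 gives $|\beta^\star_{Bla}-\beta_{Bla}|\lesssim\sqrt L\|r_a^\star\|$. Its norm is therefore $\lesssim\sqrt L\,\delta+k/n$.

By Condition 1(i), $\mathbb E\|e(X)\|^2\le2D$ and $\|e(X)\|\le D$. So (F1) bounds $\|S_{Bl}(r^\star)-\mathbb ES_{Bl}(r^\star)\|$ by a constant times $\sqrt{D\log n/N}+D\log n/N\lesssim\delta$. A union bound gives $\|S(r^\star)\|_{\max}\lessapprox\delta$ with high probability.

*Step 4: conclusion.* Since $r^\star$ is feasible, $\|S(\hat r)\|_{\max}\lessapprox\delta$ as well. The map $S$ is affine and $\|\hat r-r^\star\|_{\check w}\le3$. Proposition 2 therefore gives $\|\mathcal L(\hat r-r^\star)\|_1\lessapprox\delta$. Together with (10), this proves the theorem. ∎

## Appendix C. Proof of Theorem 3

There are at most $d^{4k}$ partitions up to a constant factor per interval, each $\mathcal W$ has dimension at most $(4k+1)(k+q)$, and $DL\le n$. This gives the size and the running time.

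We use coordinates orthonormal for $\langle\cdot,\cdot\rangle$. Let $z_i$ be the class of $X_i$, and put $\zeta_i=e(X_i)-\mu_{z_i}$. Let $\tilde w_a$ be the frequency of class $a$, and $\tilde\mu_a$ the mean of $e(X_i)$ over that class. For an empty class, put $\tilde\mu_a=\mu_a$. The implied constants below do not depend on $C_1$.

*Step 1: concentration.* The covariance $\Sigma_a$ of $e(X)$ in class $a$ is at most $\operatorname{diag}(\mu_{ajs}/\rho_{js})$. Condition 1 gives
$$\sum_aw_a\Sigma_a\preceq2\mathrm I,\qquad\operatorname{tr}\Sigma_a\le DL,\qquad\|\mu_a\|^2\le DL .$$
In each class, $\|e(X)\|^2/D$ is a sum of independent $[0,1]$-valued variables with mean at most $L$. By (6), $\|\zeta_i\|^2\le9DL$ except with probability $2n^{-10}$. Always $\|\zeta_i\|^2\le4n^2$. We may therefore apply (F1) after truncating at $\|\zeta_i\|^2\le9DL$, which shifts the means by $O(n^{-8})$.

Conditionally on the labels, (F1) gives, with high probability,
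$$\sum_a\tilde w_a\|\tilde\mu_a-\mu_a\|^2\lesssim\frac{kDL\log^2n}{N}\lesssim\frac{\delta}{C_1k^2}. \tag{11}$$

Next write $M_B=\sum_a\tilde w_a\tilde\mu_a^{B^c}\otimes\tilde\mu_a^B+\Xi_B$, where
$$\Xi_B=\frac1N\sum_i\zeta_i^{B^c}\otimes\zeta_i^B-\sum_a\tilde w_a(\tilde\mu_a-\mu_a)^{B^c}\otimes(\tilde\mu_a-\mu_a)^B .$$
Given the class, $\zeta_i^{B^c}$ and $\zeta_i^B$ are independent and centered. Each summand of the first sum thus has mean zero and variance parameter at most $\max_a\operatorname{tr}\Sigma_a\cdot\|\sum_aw_a\Sigma_a\|_{\rm op}\le2DL$. By (F1), (11) and a union bound over intervals, with high probability
$$\max_B\|\Xi_B\|_{\rm op}\lesssim\delta/(C_1k^2). \tag{12}$$

*Step 2: a good partition.* Let $V$ be the $D\times k$ matrix with columns $\sqrt{\tilde w_a}\,\tilde\mu_a$. Let $V_B$ consist of its rows for the items in $B$. The leverages $\operatorname{tr}\{V_{\{j\}}(V^\top V)^+V_{\{j\}}^\top\}$ sum to at most $k$.

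Scan the items in order. Whenever the next item would raise the total leverage of the current interval above $1/2$, close that interval and make the item a singleton. This happens at most $2k$ times, so there are at most $4k+1$ intervals. Each interval $B$ with at least two items has $V_B^\top V_B\preceq V^\top V/2$. Equivalently,
$$V_B^\top V_B\preceq V_{B^c}^\top V_{B^c}. \tag{13}$$

*Step 3: the subspace.* For such a $B$, the matrix $M_B-\Xi_B=V_{B^c}V_B^\top$ has rank at most $k$. So the $(k+1)$st singular value of $M_B$ is at most $\|\Xi_B\|_{\rm op}$. If $y$ is a unit vector supported on $B$ and orthogonal to $\mathcal W_B$, then by (13),
$$\|V_B^\top y\|_2^2\le\|V_BV_B^\top y\|_2\le\|V_{B^c}V_B^\top y\|_2\le2\|\Xi_B\|_{\rm op}.$$
The part of $V_B$ orthogonal to $\mathcal W_B$ has rank at most $k$. Its squared Frobenius norm is therefore at most $2k\|\Xi_B\|_{\rm op}$. Singletons contribute nothing. Summing over intervals and using (11) and (12),
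$$\sum_a\tilde w_a\operatorname{dist}^2(\mu_a,\mathcal W)\lesssim\delta/C_1 .$$

*Step 4: the pilot.* With high probability, $\tilde w_a\ge w_a/2$ whenever $w_a\ge100\log n/N$. The other classes satisfy $\sum w_a\|\mu_a\|^2\lesssim kDL\log n/N\lesssim\delta/C_1$. For large $C_1$, it follows that $\sum_aw_a\operatorname{dist}^2(\mu_a,\mathcal W)\le\delta/4$.

The projection of $\mu_a$ on $\mathcal W$ has norm at most $\sqrt{DL}$, so it lies within $1/n$ of a net point. Projecting that point onto the convex set $\Delta$ does not increase its distance from $\mu_a$. The resulting arrays satisfy $\sum_aw_a\|\check\mu_a-\mu_a\|^2\le\delta/2+2/n^2\le\delta$. Rounding $w$ completes the pilot. ∎

## Appendix D. Proof of Theorem 4

We may assume that $n$ exceeds $d$ times any fixed power of $kq\log n$, since otherwise the bound is trivial. By repeating components, we may also assume that all $k$ weights are positive. Theorems 1 and 3 hold for mixtures with $\kappa\le k$ components, with the same $L$ and $\delta$.

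*Step 1: running time.* Each call makes $n^{O(k^2(k+q))}$ choices, and each choice divides $\kappa$ into two positive parts. A complete recursion tree has at most $2k-1$ nodes. The list size and the running time are therefore $n^{O(k^3(k+q))}$.

*Step 2: splitting.* For a set $K$ of classes, write $W_K=\sum_{a\in K}w_a$ and $P_K=\sum_{a\in K}w_aP[\mu_a]/W_K$. For an array $g$, let $m_a$ be the mean of $T_g$ in class $a$. Suppose that
$$\max_{a\in K}\sqrt{m_a}-\min_{a\in K}\sqrt{m_a}\ge\sqrt L/3. \tag{14}$$
Since $\sqrt L/3>11k\sqrt{\log n}$, two consecutive values of $\sqrt{m_a}$ differ by more than $10\sqrt{\log n}+1$. By (6), some integer $\theta\le d$ then divides $K$ into two nonempty groups. For each class, $T_g$ falls on the wrong side of $\theta$ with probability at most $2n^{-10}$.

*Step 3: one call.* We follow one recursion tree, whose root is $(E,K)=(\Omega,[k])$. At each node, $\kappa=|K|$ and $E$ is defined by the splits at its ancestors. Thus $E$ depends only on batches with a larger first index. Each class in $K$ falls outside $E$, and each other class falls in $E$, with probability at most $2kn^{-10}$.

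With high probability, then, the observations of the batches $(\kappa,\cdot)$ that fall in $E$ are exactly those whose class is in $K$. Given which observations have their class in $K$, the three subsamples are independent samples of size $N$ from $P_K$.

If the call stops at its first step, we make the node a leaf. Otherwise $N\ge C_1^2DL$. Let $\bar\mu=\sum_{a\in K}w_a\mu_a/W_K$. Bernstein's inequality gives, with high probability and entrywise,
$$0.9\,(\bar\mu+1/D)\le\rho\le1.1\,(\bar\mu+1/D). \tag{15}$$
So Condition 1(i) holds for $P_K$. There are three cases.

(a) *Condition 1(ii) fails.* Take $g_{js}=1/(D\rho_{js})$. Some class has $m_a>L$, while the mean of $T_g$ under $P_K$ is at most $2$. So (14) holds, and we split the node by Step 2.

(b) *Condition 1(ii) holds, but Condition 2(ii) fails for the pilot given by Theorem 3.* Then $m=\rho(Z_a)>L$ for some $a\in\mathcal A$. Let $g$ be the indicator array of $Z_a$. As in Step 2 of Section B.2, $\|\mu_a-\check\mu_a\|^2\le2$. Hence
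$$m_a=\mu_a(Z_a)\le m/4+\sqrt{2m}.$$
By (15), $\bar\mu(Z_a)\ge0.9m-1$, so some class in $K$ has mean at least $0.9m-1$. Since $m>L\ge1200$, (14) holds, and we again split the node.

(c) *Both conditions hold.* Then Theorem 1 applies to the third subsample, and we make the node a leaf.

Cases (a) and (b) require $|K|\ge2$ and strictly reduce $|K|$. So the tree has at most $2k-1$ nodes, and its leaves partition the classes. Every split used here is among those enumerated by the procedure.

*Step 4: the list.* At each leaf, the list contains a mixture $\hat P_K$ with at most $|K|$ components and
$$\|\hat P_K-P_K\|_1\lessapprox\min\{1,\sqrt{d/N}\}.$$
With high probability, either $W_K\le100\log n/n_0$ or $N\ge n_0W_K/2$. In both cases, $W_K\|\hat P_K-P_K\|_1\lessapprox\sqrt{d/n}$.

Combine the leaves, rounding the mixing proportion at each split to a multiple of $1/n$. This shows that $\mathrm{List}(\Omega,k)$ contains a mixture whose distance from $P^\star$ is $\lessapprox\sqrt{d/n}$.

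*Step 5: selection.* The reserved batch is independent of the list, and the logarithm of the list size is $\lessapprox1$. By Hoeffding's inequality, the last term in (F4) is $\lessapprox n^{-1/2}$ with high probability. The probabilities $P_i(A)$ are simulated to accuracy $1/n$, which adds $O(1/n)$ to the bound. Hence $\|\hat P_n-P^\star\|_1\lessapprox\sqrt{d/n}$. The total failure probability is $O(kn^{-5})\le1/n$. ∎
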